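\documentclass[10pt]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\def\O{\mathcal{O}}
\def\G{\mathscr{G}}
\def\F{\mathcal{F}}
\def\M{\mathcal{M}}
\def\X{\mathfrak{X}}
\def\U{\mathfrak{U}}
\def\La{\Lambda}
\def\ph{\varphi}
\def\Zp{\mathbb{Z}_p}
\def\Qp{\mathbb{Q}_p}
\def\Zb{\breve{\mathbb{Z}}_p}
\def\Bdr{B_{\mathrm{dR}}^+}
\def\Fil{\mathrm{Fil}}
\def\GL{\mathrm{GL}}
\def\Hdg{\mathrm{Hdg}}
\def\ord{\mathrm{ord}}
\def\red{\mathrm{red}}
\def\spe{\mathrm{sp}}
\def\om{\underline{\omega}}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theon}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\newtheorem{question}[theo]{Question}

\begin{document}

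\title{Integral Hodge bundles and $p$-adic pluripotential theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group over $\Zp$ with a minuscule cocharacter. Integral $p$-adic Hodge theory puts a norm on each fibre of the Hodge line bundle of the Hodge--Tate flag variety. We prove that these norms form the equilibrium metric of a compact $G(\Zp)$-orbit, and that this metric is characterized by a Monge--Amp\`ere equation. It determines the integral models of unramified local Shimura varieties, in the sense conjectured by Fargues. For a $p$-divisible group we recover the whole Hodge lattice and the Newton polygon from the potential theory of the Tate module. This gives an optimal $p$-adic Schwarz lemma in several variables.
\end{abstract}

\maketitle

\section*{Introduction}

We compute the integral structure of Hodge bundles from Hodge--Tate periods, and then use it to recover integral models from their generic fibres.

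Fargues proved that an unramified Rapoport--Zink space is determined by its generic fibre together with an $\O^+$-lattice in the Hodge bundle (\cite{F2} th.~5.6). He observed that this lattice is not visible through the period maps (rem.~5.8), and conjectured that every unramified local Shimura variety carries such a lattice (conj.~5.11). The classification theorems over $\O_C$ (\cite{SW1}, \cite{SW2}) imply that it is some function of the Hodge--Tate period. To our knowledge this function had been computed only in special cases, such as complex multiplication (\cite{Co}), and was otherwise known up to a factor $p^{1/(p-1)}$ (\cite{F0}). We show that {\it it is the solution of an extremal problem for polynomials}. The prime $p$ is arbitrary.

\subsection*{Description of the sections}

Section \ref{s1} recalls what we need about formal groups and semipositive metrics.
\smallskip

In section \ref{s2} we take a formal $p$-divisible group over $\O_C$, its lattice $\omega$ of invariant differentials, and the compact subgroup $\Gamma\subset\omega$ which is the image of the Hodge--Tate map. Using the rigid analytic $p$-divisible group we compute the Green function of $\Gamma$ (th.~\ref{green}). Its behaviour at infinity gives the norm with unit ball $\omega$:
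$$
\|w\|=p^{-\frac1{p-1}}\ \sup\big\{\,|P^{\mathrm{top}}(w)|^{1/\deg P}\ :\ P \text{ a nonconstant polynomial},\ P(\Gamma)\subset\O_C\big\},
$$
where $P^{\mathrm{top}}$ is the leading form of $P$. The proof uses the polynomials of $p$-adic Fourier theory (\cite{ST} and \cite{BK} for Lubin--Tate groups, \cite{GHH} and \cite{KS} for the general theory).
\smallskip

In section \ref{s3} we read {\it the Newton polygon} off the small neighbourhoods of $\Gamma$ (th.~\ref{newton}). We deduce a Schwarz lemma for every finitely generated $\Zp$-module spanning $C^d$ (th.~\ref{schwarz}). The lemmas of Serre, Robba and Roy (\cite{Se}, \cite{Ro}, \cite{Roy}) concern product sets and their perturbations. For $\Gamma\subset\overline{\mathbb Q}_p^{\,d}$ our exponent is optimal, because weakly admissible implies admissible.
\smallskip

Section \ref{s4} prepares the main theorem. Let $G$ be a reductive group over $\Zp$, possibly exceptional, and $\mu$ a minuscule cocharacter. Let $\F$ be the flag variety, $L$ its Hodge line bundle, and $\|\cdot\|_0$ the metric given by their smooth model. A point $x\in\F(C)$ is the period of a Breuil--Kisin--Fargues module, which defines a norm $\|\cdot\|_\Hdg$ on $L_x$. We approximate this norm by finitely many modifications of a trivial torsor.
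\smallskip

The main theorem is proved in section \ref{s5}. Let $\F^\ord\subset\F(C)$ be the $\mu$-ordinary orbit of $G(\Zp)$. It is $\F(\Qp)$ when $G$ is split.

\begin{theon}[th.~\ref{main}]
\begin{enumerate}
\item The norms $\|\cdot\|_\Hdg$ come from a continuous semipositive metric on $L$.
\item There is an explicit $c_\mu\in\mathbb Q$ such that $\|\cdot\|_\Hdg=p^{c_\mu}e^{-\psi}\|\cdot\|_0$, where
$$
\psi(x)=\sup\big\{\tfrac1m\log\|s(x)\|_0\ :\ m\ge1,\ s\in H^0(\F_C,L^{m}),\ \|s\|_0\le1\text{ on }\F^\ord\big\}.
$$
\item The Monge--Amp\`ere measure of this metric is the $G(\Zp)$-invariant measure on $\F^\ord$ of mass $\deg_L\F$. This property determines the metric up to a constant.
\end{enumerate}
\end{theon}

The proof has three steps.
\begin{itemize}
\item A reciprocity law allows us to reverse the order of the modifications.
\item In the reversed order they are parametrized by a smooth projective scheme, whose generic fibre is a power of $\F$ and whose special fibre maps to the Witt vector affine Grassmannian. Semipositivity then follows from the ampleness theorem of Bhatt--Scholze.
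\item A deformation of any module to an ordinary one gives a maximum principle.
\end{itemize}

Section \ref{s6} returns to integral models. We show that {\it a morphism from the generic fibre of a normal formal scheme extends to the integral model if and only if the pullback of this metrized line bundle is trivial locally on the formal scheme} (th.~\ref{minimal}). This proves Fargues's conjecture. The conjecture presupposes the existence of the integral model, and we do not construct that model here. The criterion also holds for parahoric Rapoport--Zink spaces and for Shimura varieties of Hodge type, which answers rem.~5.12 and question~5.13 of \cite{F2}. The mapping property of \cite{MY} asks for an extension of the whole universal object, whereas one line bundle suffices here.

\section{Recollections}\label{s1}

Let $C$ be a complete algebraically closed extension of $\breve{\mathbb Q}_p$ with residue field $\kappa$. We normalize $|p|=1/p$ and $v(p)=1$.

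Let $\G$ be a formal $p$-divisible group over $\O_C$ of dimension $d\ge1$ and height $h$. Its generic fibre $\G^{\mathrm{rig}}$ is a rigid analytic $p$-divisible group (\cite{F1}; see \cite{Ge} for families), and any coordinates on $\G$ identify it with the open unit ball. Let $\omega$ be the module of invariant differentials and $V=\omega[\frac1p]$. The Hodge--Tate map embeds $\mathrm{Hom}(\G,\widehat{\mathbb G}_m)\simeq\Zp^h$ in $\omega$, and we call its image $\Gamma$. By \cite{SW1} th.~B, the pairs $(V,\Gamma)$ so obtained are exactly those where $\Gamma$ is a finitely generated $\Zp$-submodule spanning $V$.

\begin{defi}
Let $K\subset V$ be bounded and Zariski dense, and write $\|P\|_K=\sup_K|P|$. The {\it Green function} and the {\it Robin function} of $K$ are
$$
\psi_K(w)=\sup_P\frac1{\deg P}\log^+\frac{|P(w)|}{\|P\|_K},\qquad
R_K(w)=\sup_P\Big(\frac{|P^{\mathrm{top}}(w)|}{\|P\|_K}\Big)^{1/\deg P},
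$$
where $P$ runs over the nonconstant polynomials on $V$.
\end{defi}

Now let $L$ be an ample line bundle on a projective variety $X$ over $C$. A continuous metric on $L$ over the Berkovich space $X^{\mathrm{an}}$ is {\it semipositive} if it is a uniform limit of metrics given by nef $\mathbb Q$-models. It then has a Monge--Amp\`ere (Chambert-Loir) measure $\mathrm{MA}$, positive of mass $\deg_LX$. We use three facts about such a metric.
\begin{enumerate}
\item[(P1)] It is a uniform limit of Fubini--Study metrics (\cite{BE} th.~7.8). Hence for $x\in X(C)$ and $\varepsilon>0$ there are $m\geq 1$ and $0\ne s\in H^0(X,L^m)$ with $\|s(x)\|\ge e^{-m\varepsilon}\sup\|s\|$.
\item[(P2)] Let $f$ be a continuous function. If multiplying the metric by $e^{-tf}$, $t\ge0$, changes none of the sup norms on the spaces $H^0(X,L^m)$, then $\int f\,\mathrm{MA}=0$. Indeed this integral is the derivative at $t=0$ of the relative volume of these norms (\cite{BGM} th.~A).
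\item[(P3)] Two such metrics with the same measure are proportional (\cite{YZ} \S2).
\end{enumerate}

\section{Rigid analytic $p$-divisible groups and Green functions}\label{s2}

Let $z:\G^{\mathrm{rig}}\to V^\vee$ be the logarithm. For $w\in V$ let $E_w=\exp(w\cdot z)$, a germ of character at the origin. For $\gamma\in\Gamma$, $E_\gamma$ is the corresponding character of $\G$. If $P$ is a polynomial on $V$ and $f$ is a germ of function at the origin, put
$$
\langle P,f\rangle=\big(P(\partial/\partial z)f\big)(0),\qquad\text{so that}\qquad \langle P,z^JE_w\rangle=(\partial^JP)(w).
$$
Let $y=(y_1,\dots,y_d)$ be coordinates on $\G$, and let $w_i$ be the coordinates of $w$ in the basis of $\omega$ given by the $dy_i(0)$. We can expand
\begin{equation}\label{PI}
E_w=\sum_IP_I(w)\,y^I,\qquad P_I^{\mathrm{top}}=w^I/I!,\qquad P=\sum_I\langle P,y^I\rangle P_I .
\end{equation}
For $r\in\,]0,1]^d$ put
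$$
\|P\|_{y,r}=\max_I|\langle P,y^I\rangle|\,r^{-I},\qquad N_{y,r}(w)=p^{\frac1{p-1}}\max_ir_i|w_i|.
$$

\begin{lemme}\label{robin}
If $\|P\|_K\le\|P\|_{y,r}$ for all $P$, then $R_K\ge N_{y,r}$. If $\|P\|_{y,r}\le c\,(\deg P)^h\|P\|_K$ for some constant $c$ and all nonconstant $P$, then $R_K\le N_{y,r}$.
\end{lemme}
\begin{proof}
For the first claim use the $P_I$ with leading form $w_i^k/k!$ and let $k\to\infty$. For the second, (\ref{PI}) and $|I!|\ge p^{-|I|/(p-1)}$ give $|P^{\mathrm{top}}(w)|\le\|P\|_{y,r}N_{y,r}(w)^{\deg P}$. Apply this to the powers of $P$.
\end{proof}

Let $U_0\subset\G^{\mathrm{rig}}$ be the closed ball of radius $|p|^2$. The logarithm identifies it with the ball $p^2\omega^\vee$. Put
$$
U_n=[p^n]^{-1}(U_0),\qquad \Gamma_n=\Gamma+p^n\omega .
$$
For an affinoid neighbourhood $U$ of $0$ let $\|P\|_U^*=\sup\{|\langle P,f\rangle|:f\in\O^+(U)\}$. This decreases when $U$ grows. It equals $\|P\|_{y,r}$ when $U$ is the polydisc $\{|y_i|\le r_i\}$.

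\begin{lemme}\label{fourier}
For $n\ge2$ we have $\|P\|_{\Gamma_n}\le\|P\|^*_{U_n}\le p^{nh}\|P\|_{\Gamma_{n-2}}$.
\end{lemme}
\begin{proof}
If $w=\gamma+p^nb$ with $\gamma\in\Gamma$ and $b\in\omega$, then $E_w=E_\gamma\cdot(E_b\circ[p^n])$ extends to an element of $\O^+(U_n)$. This gives the first inequality.

The map $[p^n]:U_n\to U_0$ is a Galois covering with group $\G[p^n](\O_C)$, of order $p^{nh}$. The characters of this group are the restrictions of the $E_\gamma$, for $\gamma$ in a set of representatives of $\Gamma/p^n\Gamma$. Decomposing $f\in\O^+(U_n)$ into eigenfunctions, we get near the origin
$$
f=\sum_\gamma E_\gamma\sum_Jf_{\gamma,J}\,(p^nz)^J,\qquad |f_{\gamma,J}|\le p^{nh}|p|^{-2|J|}.
$$
Thus $\langle P,f\rangle=\sum f_{\gamma,J}\,p^{n|J|}(\partial^JP)(\gamma)$. We conclude by Cauchy's inequality $|(\partial^JP)(\gamma)|\le|p|^{-(n-2)|J|}\|P\|_{\Gamma_{n-2}}$.
\end{proof}

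\begin{theo}\label{green}
\begin{enumerate}
\item We have $\psi_\Gamma(w)=-\log r(w)$, where $r(w)$ is the largest $r\le1$ such that $E_w$ converges on the open ball of radius $r$ in $\G^{\mathrm{rig}}$.
\item The Robin function $R_\Gamma$ is the norm on $V$ whose unit ball is $p^{1/(p-1)}\omega$.
\end{enumerate}
\end{theo}
\begin{proof}
Fix a basis $(\gamma_j)$ of $\Gamma$ and $n_0$ with $p^{n_0}\omega\subset\sum\O_C\gamma_j$. Let $P$ have degree $k\ge1$, and let $n$ be minimal with $p^n>k$. The Mahler coefficients of $P(\sum t_j\gamma_j)$ are bounded by $\|P\|_\Gamma$. For $j<p^n$ the polynomial $\binom tj$ is bounded by $1$ on $\Zp+p^n\O_C$. Hence $\|P\|_{\Gamma_{n+n_0}}=\|P\|_\Gamma$. Lemma \ref{fourier} now gives the right half of
\begin{equation}\label{comp}
\|P\|_\Gamma\le\|P\|_{y,1}\le c\,k^h\|P\|_\Gamma ,
\end{equation}
with $c$ independent of $P$. The left half holds because $E_\gamma\in\O_C[[y]]$ for $\gamma\in\Gamma$. Point (2) follows from lemma \ref{robin}.

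Since $\|P_I\|_\Gamma\le1$, we have $|P_I(w)|\le e^{|I|\psi_\Gamma(w)}$, so $r(w)\ge e^{-\psi_\Gamma(w)}$. Conversely, $E_w$ is a character of the open ball of radius $r(w)$. It has no zero there, so it has absolute value $1$, and $|P_I(w)|\le r(w)^{-|I|}$. By (\ref{PI}) and (\ref{comp}), $|P(w)|\le c\,k^hr(w)^{-k}\|P\|_\Gamma$. Applying this to the powers of $P$ gives $\psi_\Gamma(w)\le-\log r(w)$.
\end{proof}

The theorem computes the Hodge lattice of any $p$-divisible group over $\O_C$, since neither $\omega$ nor $\Gamma$ changes on passing to the identity component.

\begin{exem}
From $\Gamma\subset\O_C\Gamma$ we recover the inclusion $p^{1/(p-1)}\omega\subset\O_C\Gamma$ of \cite{F0}. For $d=1$, point (2) says that $\Gamma$ always has capacity $|p|^{1/(p-1)}$. For the Lubin--Tate group of a field $E$ with invariants $e,q$ we have $\Gamma=\Omega\,\O_E$, and $\O_E$ has capacity $|p|^{1/e(q-1)}$. This gives the known value $v(\Omega)=\frac1{p-1}-\frac1{e(q-1)}$.
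\end{exem}

\section{Newton polygons and a Schwarz lemma in several variables}\label{s3}

Let $\lambda_1\ge\dots\ge\lambda_d$ be the slopes of $\G_\kappa$, where an isoclinic factor of dimension $d'$ and height $h'$ contributes $d'$ copies of $d'/h'$. We write $\asymp$ for equality up to factors bounded above and below as $n\to\infty$.

\begin{lemme}\label{polydisc}
There are an integer $n_1$ and, for each $n\ge1$, a polydisc $D_n=\{|y_i|\le r_i\}$ in coordinates $y$ on $\G$ depending on $n$, such that
$$
U_n\subset D_n\subset U_{n+n_1},\qquad r_1\le\dots\le r_d,\qquad -\log r_i\asymp p^{-n/\lambda_i}.
$$
\end{lemme}
\begin{proof}
Choose a section $\kappa\to\O_C/p$. By \cite{SW1} th.~5.1.4 there is a quasi-isogeny between $\G_\kappa\otimes\O_C/p$ and $\G\otimes\O_C/p$, which we may take to be the identity over $\kappa$. By finite presentation it is an isomorphism modulo some $\varpi$ with $|p|\le|\varpi|<1$. Let $D_n$ be the preimage under $[p^n]$ of the closed ball of radius $|\varpi|$. The two inclusions hold as soon as $[p^{n_1}]$ maps this ball into $U_0$.

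By the structure theorem for finite connected group schemes over a perfect field, the ideal of $\G_\kappa[p^n]$ is $(y_1^{p^{e_1}},\dots,y_d^{p^{e_d}})$ in suitable coordinates, with $e_1\le\dots\le e_d$. View these as coordinates on $\G\otimes\O_C/\varpi$ and lift them to $\G$. The components of $[p^n]$ and the $y_i^{p^{e_i}}$ generate the same ideal modulo $\varpi$. So $D_n$ is the polydisc with radii $r_i=|\varpi|^{p^{-e_i}}$.

It remains to see that $e_i=n/\lambda_i+O(1)$. If $\mathbb D$ is the contravariant Dieudonn\'e module, $\sum_i\min(e_i,m)$ is the length of $\mathbb D/(p^n\mathbb D+F^m\mathbb D)$. An isogeny changes this length by an amount bounded independently of $n$ and $m$. By Dieudonn\'e--Manin the length is therefore $\sum_i\min(n/\lambda_i,m)+O(1)$. We conclude with the identity $\sum_{i\le j}e_i=\max_m\big(\sum_i\min(e_i,m)-(d-j)m\big)$.
\end{proof}

Put
$$
\varepsilon_i(n)=\sup_{\substack{V'\subset V\\ \dim V'=i}}\ \inf_{0\ne w\in V'}\log\frac{R_\Gamma(w)}{R_{\Gamma_n}(w)},\qquad \eta(n)=\sup_{\Gamma_n}\psi_\Gamma .
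$$

\begin{theo}\label{newton}
We have $\varepsilon_i(n)\asymp p^{-n/\lambda_i}$ for $1\le i\le d$, and $\eta(n)\asymp p^{-n/\lambda_1}$. In particular $1/\lambda_1$ is the exact H\"older exponent of $\psi_\Gamma$ along $\Gamma$.
\end{theo}
\begin{proof}
Let $N_n$ be the norm $N_{y,r}$ attached to $D_n$. For large $n$, lemmas \ref{fourier} and \ref{polydisc} give
$$
\|P\|_{\Gamma_n}\le\|P\|^*_{D_{n-n_1}},\qquad \|P\|^*_{D_{n+2}}\le p^{(n+2)h}\|P\|_{\Gamma_n}.
$$
So $N_{n-n_1}\le R_{\Gamma_n}\le N_{n+2}$ by lemma \ref{robin}. By theorem \ref{green}, $R_\Gamma=N_{y,1}$ in any coordinates. Hence replacing $R_{\Gamma_n}$ by $N_n$ in the definition of $\varepsilon_i$ yields $-\log r_i$. This proves the first claim.

For $w\in\Gamma_n$, $E_w$ converges on $D_{n-n_1}$. So $\eta(n)=O(p^{-n/\lambda_1})$ by theorem \ref{green}. Finally $\|P\|_{\Gamma_n}\le e^{\eta(n)\deg P}\|P\|_\Gamma$. This gives $R_\Gamma\le e^{\eta(n)}R_{\Gamma_n}$, and so $\eta(n)\ge\varepsilon_1(n)$.
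\end{proof}

Now start from any finitely generated $\Zp$-module $\Gamma$ spanning $C^d$, and let $\G$ be the associated formal group. As in \cite{Wa}, its {\it Dirichlet exponent} is
$$
\nu(\Gamma)=\min_{V'\subsetneq C^d}\frac{\operatorname{rk}_{\Zp}\Gamma/(\Gamma\cap V')}{\operatorname{codim}V'} .
$$
Write $|f|_r$ for the Gauss norm on the closed ball $\mathbb B(r)\subset C^d$.

\begin{theo}\label{schwarz}
\begin{enumerate}
\item There are $c,r_0>0$ with the following property. Let $R\ge r\ge r_0$ and $m,n\ge1$. If $f$ is analytic on $\mathbb B(R)$ and has a zero of order at least $m$ in each class of $\Gamma$ modulo $p^n\Gamma$, then
$$
|f|_r\le(r/R)^{c\,m\,p^{n/\lambda_1}}\,|f|_R .
$$
\item This fails if $1/\lambda_1$ is replaced by a number greater than $\nu(\Gamma)$.
\item If $\Gamma\subset\overline{\mathbb Q}_p^{\,d}$, then $1/\lambda_1=\nu(\Gamma)$.
\end{enumerate}
\end{theo}
\begin{proof}
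(1) Choose $r_1\in|C^\times|$ with $\omega\subset\mathbb B(r_1)$. By theorem \ref{green}, $\psi_\Gamma$ is bounded on $\mathbb B(r_1)$ by some $b>0$, and we may assume that $r_0=e^{2b}r_1$ lies in $|C^\times|$. Normalize $|f|_{r_0}=1$, and let $k$ be the largest degree of a monomial of $f$ attaining this norm. Since $f$ has a zero, $k\ge1$. The function $\log|f|_r$ is convex in $\log r$, with right slope $k$ at $r_0$. So it suffices to bound $k$ from below.

Let $P$ be the part of $f$ of degree $\le3k$. Then $|f-P|_{r_1}\le e^{-6bk}$ and $|P|_{r_1}\ge e^{-2bk}$, whence $\|P\|_\Gamma\ge e^{-5bk}$. Thus $f$ and $P$ have the same sup norm on $\Gamma$ and on $\Gamma_{n-1}$. Expanding $f$ at its zeros gives
$$
\|f\|_\Gamma\le p^{-m}\|f\|_{\Gamma_{n-1}}\le p^{-m}e^{3k\,\eta(n-1)}\|f\|_\Gamma .
$$
Hence $3k\,\eta(n-1)\ge m\log p$, and theorem \ref{newton} applies.

(2) Let $V'$ attain $\nu(\Gamma)$ and let $\bar\Gamma$ be the image of $\Gamma$ in $C^d/V'$. By counting coefficients, some nonzero polynomial on $C^d/V'$ of degree $O(mp^{n\nu(\Gamma)})$ vanishes to order $m$ on a set of representatives of $\bar\Gamma/p^n\bar\Gamma$. Its pullback $f$ satisfies the hypothesis of (1), and $|f|_r\ge(r/R)^{\deg f}|f|_R$.

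(3) We may take $C=\mathbb C_p$. On the Fargues--Fontaine curve $X$, the bundle $\mathcal E$ with the slopes of $\G_\kappa$ is the modification of $\Gamma^\vee\otimes\O_X$ which allows simple poles at $\infty$ in the directions $V^\vee\subset\Gamma^\vee\otimes C$ (\cite{SW1} prop.~5.1.6). This subspace is defined over a finite extension of $\Qp$. So $\mathcal E$ is the bundle of a filtered isocrystal with trivial Frobenius. The theorem of Colmez--Fontaine, in the form of \cite{FF} \S10.5, says that the Harder--Narasimhan filtration of $\mathcal E$ comes from sub-isocrystals. These are the annihilators of the submodules $\Gamma'\subset\Gamma$. So for some $\Gamma'$,
$$
\lambda_1=\frac{\operatorname{codim}C\Gamma'}{\operatorname{rk}\Gamma/\Gamma'}\le\frac1{\nu(\Gamma)} .
$$
The opposite inequality follows from (1) and (2).
\end{proof}

\section{Breuil--Kisin--Fargues modules at finite level}\label{s4}

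\subsection{The Hodge norm}

Let $\La$ be a finite free $\Zp$-module and $G\subset\GL(\La)$ a closed reductive subgroup with connected fibres. Fix a maximal torus and a Borel subgroup $T\subset B$ over $\Zp$, and an antidominant minuscule cocharacter $\mu$ of $T_{\Zb}$. Let $P\supset B$ be the parabolic whose roots have $\mu$-weight $\le0$. Put $\F=G/P$, with base point $o$, and
$$
\F^\ord=G(\Zp)\cdot o .
$$
A point $x\in\F$ defines an increasing filtration $\Fil_\bullet(x)$ of $\La$, where $\Fil_i(o)$ is the sum of the weight spaces of weight $\le i$. The {\it Hodge line bundle} is $L=\bigotimes_j(\det\mathrm{gr}_j)^{\otimes j}$. Let $\tau$ be a basis of $L_o$ over $\Zb$, and $\chi$ the character by which $P$ acts on it.

We assume that the weights of $\mu$ on $\La$ lie in an interval $[0,a]$, so that
$$
L=\bigotimes_{i\ge0}\det(\La/\Fil_i),
$$
which is ample. This loses nothing. One can pass to $G\times\mathbb G_m$ and shift the weights, which changes the metrized line bundles below only by a constant.

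An $\O_C$-lattice $\mathcal N\subset\La_C$ defines a norm on $L_x$ through its images in the $\La_C/\Fil_i(x)$. We write it $p^{\delta(\mathcal N)}\|\cdot\|_0$, where $\|\cdot\|_0$ corresponds to $\La_{\O_C}$. If $\mathcal N=\gamma\La_{\O_C}$ and $x=\gamma o$ with $\gamma\in G(C)$, this is the norm for which $\gamma\tau$ has norm $1$.

Let $A=W(\O_{C^\flat})$, with Frobenius $\ph$ and Fontaine's map $\theta:A\to\O_C$. With $\epsilon=(1,\zeta_p,\dots)$ put
$$
\pi=[\epsilon^{1/p}]-1,\qquad\xi=\ph(\pi)/\pi,\qquad\xi_n=\ph^{-n}(\xi),\qquad\theta_n=\theta\circ\ph^n .
$$
The $(\xi_n)=\ker\theta_n$ are distinct prime ideals. For $n\ge1$ we have $\theta_n(\xi)=p$, $v(\theta(\xi_n))=p^{-n}$ and $\pi=\xi_1\cdots\xi_n\,\ph^{-n}(\pi)$. The next lemma is a form of \cite{BMS} lemma 4.26.

\begin{lemme}\label{integral}
Let $R$ be a perfect $C^\flat$-algebra with a power-multiplicative norm and unit ball $R^\circ$. Let $g\in G(W(R))$ satisfy $\ph(g)=gk\mu(\xi)$ with $k\in G(W(R^\circ))$. Then the matrices $g$ and $\pi^ag^{-1}$ have entries in $W(R^\circ)$.
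\end{lemme}
\begin{proof}
The seminorm $|\sum[u_i]p^i|_n=\max_{i\le n}|u_i|$ is ultrametric and submultiplicative, and $|\ph(u)|_n=|u|_n^p$. Hence $|g|_n^p\le|g|_n$ for all $n$. The same argument applies to the equation $\ph(\pi^ag^{-1})=\big(\xi^a\mu(\xi)^{-1}k^{-1}\big)\pi^ag^{-1}$.
\end{proof}

\begin{defi}
A {\it Breuil--Kisin--Fargues module} of type $\mu$, with trivialized \'etale realization, is a class in $G(W(C^\flat))/G(A)$ having a representative $g$ with
$$
\ph(g)=gk\mu(\xi),\qquad k\in G(A).
$$
By lemma \ref{integral}, $g\in G(A[\frac1\pi])$ and $M=g\La_A$ is contained in $\La_A$. The {\it Hodge--Tate period} is $x=\theta(gk)o$. The {\it Hodge norm} $\|\cdot\|_\Hdg=p^{\delta_\Hdg}\|\cdot\|_0$ on $L_x$ is the norm defined by the lattice $\theta(M)$.
\end{defi}

This norm also appears in the theory of heights (\cite{Ad}). For $x\in\F(C)$ put $\Xi(x)=\gamma\mu(\xi)\La_{\Bdr}$, where $\gamma\in G(\Bdr)$ satisfies $\theta(\gamma)o=x$. Since $\mu$ is minuscule this lattice does not depend on $\gamma$, and it determines $x$. The period of $g$ is characterized by $\ph(g)\La_{\Bdr}=\Xi(x)$.

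Every $x\in\F(C)$ is a period. This follows from Fargues's classification of Breuil--Kisin--Fargues modules by pairs $(\La,\Xi)$ (\cite{SW2} th.~14.1.1) and the triviality of $G$-torsors on the punctured spectrum of $A$ (\cite{An}); see \cite{PR} \S\S2.4--2.5.

\subsection{Finitely many modifications}

Fix $x\in\F(C)$. For a finite set $S\subset\mathbb N$ and $n\in\mathbb N\setminus S$ put
$$
\La_S=\{u\in\La_A:\ \ph^j(u)\in\Xi(x)\text{ for all }j\in S\},\qquad\delta(S,n)=\delta\big(\theta_n(\La_S)\big).
$$
The following lemma shows that $\theta_n(\La_S)$ is indeed a lattice.

\begin{lemme}\label{modif}
We have $\La_S=g_S\La_A$ with $g_S\in G(A[\xi_j^{-1}:j\in S])$. If $k\in G(A)$ satisfies $\theta_n(g_S)\theta(k)o=x$, one can take $g_{S\cup\{n\}}=g_S\,\ph^{-n}(k\mu(\xi))$.
\end{lemme}
\begin{proof}
We argue by induction from $g_\emptyset=1$. Such a $k$ exists because $G(A)\to\F(\O_C)=\F(C)$ is onto. The element $\gamma=\ph^n(g_S)k$ lies in $G(\Bdr)$ and can be used to define $\Xi(x)$. So for $u\in\La_A$, the vector $g_S\ph^{-n}(ku)$ lies in $\La_{S\cup\{n\}}$ if and only if $u\in\La_A\cap\mu(\xi)\La_{\Bdr}=\mu(\xi)\La_A$.
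\end{proof}

\begin{lemme}\label{approx}
If $M$ has period $x$, then $\ph^{-N}(\pi)^a\La_{[1,N]}\subset M\subset\La_{[1,N]}$ for all $N\geq 0$. Consequently
$$
\delta_\Hdg=\delta([1,N],0)+O(p^{-N})\quad\text{uniformly in }x.
$$
\end{lemme}
\begin{proof}
For $n\ge1$ we have $\ph^n(g)\in gk\mu(\xi)G(\Bdr)$, so $\ph^n(g)\La_{\Bdr}=\Xi(x)$. This gives the second inclusion. Let $u\in\La_{[1,N]}$ and $u'=\pi^ag^{-1}u\in\La_A$. For $1\le n\le N$ we get $\ph^n(u')\in\xi^a\La_{\Bdr}$, so $\xi_n^a$ divides $u'$. Hence $(\xi_1\cdots\xi_N)^a$ divides $u'$, which is the first inclusion. Finally $v(\theta\ph^{-N}(\pi))=p^{-N}/(p-1)$.
\end{proof}

In particular $\delta_\Hdg$ is a function of $x$ alone. It is $G(\Zp)$-invariant and unchanged by extension of $C$. At $x=o$ we can take all $k=1$ in lemma \ref{modif}. So, with $\sigma$ the Frobenius of $\Zb$, its value on $\F^\ord$ is
\begin{equation}\label{cmu}
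c_\mu=\sum_{n\ge1}p^{-n}\langle\chi,\sigma^{-n}\mu\rangle .
\end{equation}

\begin{lemme}[reciprocity]\label{recip}
For distinct $m,n\notin S$,
$$
p^{-n}\big(\delta(S\cup\{m\},n)-\delta(S,n)\big)=p^{-m}\big(\delta(S\cup\{n\},m)-\delta(S,m)\big).
$$
\end{lemme}
\begin{proof}
Over a valuation ring $\O$ of rank one, call $\sum v(c_j)$ the length of $\bigoplus\O/c_j$. Over $\O_{C^\flat}$ it extends to an additive function $\ell$ on all modules (\cite{NR}), and then by d\'evissage to the $A$-modules killed by a power of $p$. A finitely presented torsion $\O_C$-module of length $t$, viewed as an $A$-module through $\theta_n$, has $\ell=p^{-n}t$. Indeed $A/(\xi_n,[c])=\O_{C^\flat}/c$ when $v(c)$ is small, and $v(\theta_n[c])=p^nv(c)$.

We compute $\ell$ of $Z=\La_S/(\La_{S\cup\{m\}}+\La_{S\cup\{n\}})$. It is the cokernel of
$$
Q'=\La_{S\cup\{m\}}/\La_{S\cup\{m,n\}}\longrightarrow Q=\La_S/\La_{S\cup\{n\}} .
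$$
By lemma \ref{modif}, multiplication by $\xi_n^i$ identifies $\xi_n^iQ/\xi_n^{i+1}Q$ with the image of $\theta_n(\La_S)$ in $\La_C/\Fil_i(x)$, and similarly for $Q'$. So the map is injective on graded pieces, and the lengths of its graded cokernels add up to $\delta(S\cup\{m\},n)-\delta(S,n)$. The left side of the lemma is therefore $\ell(Z)$, which is symmetric in $m$ and $n$.
\end{proof}

\begin{prop}\label{limit}
Uniformly in $x\in\F(C)$,
$$
\delta_\Hdg=\lim_{N\to\infty}\ \frac{\sum_{n=0}^Np^{-n}\,\delta([0,n-1],n)}{\sum_{n=0}^Np^{-n}} .
$$
\end{prop}
\begin{proof}
For an ordering $n_0,\dots,n_N$ of $[0,N]$ consider $\sum_jp^{-n_j}\delta(\{n_0,\dots,n_{j-1}\},n_j)$. By lemma \ref{recip} this sum is unchanged when two neighbours are exchanged, so it does not depend on the ordering. The increasing order gives the numerator. Since $\ph^n(\La_{[n+1,N]})=\La_{[1,N-n]}$, the decreasing order gives $\sum_np^{-n}\delta([1,N-n],0)$. By lemma \ref{approx} this is $\delta_\Hdg\sum_np^{-n}+O(Np^{-N})$.
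\end{proof}

\section{An equilibrium theorem}\label{s5}

\subsection{A degeneration of the powers of the flag variety}

For a $\Zb$-algebra $R$, let $F$ be the Frobenius of $W(R)$ and $w_i$ the ghost components. Put $L^+G(R)=G(W(R))$, and let $H\subset L^+G$ be the preimage of $P$ under $w_0$. Because $\mu$ is minuscule, there is a homomorphism of $\Zb$-group schemes $\Phi:H\to L^+G$ such that
$$
\Phi(h)=F\big(\mu(p)^{-1}h\,\mu(p)\big)\quad\text{in }G(W(R)[\tfrac1p])
$$
(B\"ultel--Pappas, \cite{BP} prop.~3.1.2). Let $Y_N$ be the quotient of $(L^+G)^{N+1}$ by the action of $H^{N+1}$ given by
$$
(k_0,\dots,k_N)\longmapsto\big(k_0h_0,\ \Phi(h_0)^{-1}k_1h_1,\ \dots,\ \Phi(h_{N-1})^{-1}k_Nh_N\big).
$$
Let $\mathcal L_n$ be the line bundle on $Y_N$ attached to the character $\chi(w_0(h_n))$.

The map $L^+G\to L^+G/H=\F$ has Zariski local sections. So $Y_N\to Y_{N-1}$ is a Zariski locally trivial bundle with fibre $\F$, on which $\mathcal L_N$ is relatively ample. Thus $Y_N$ is smooth and projective over $\Zb$. The perfection of its special fibre is one of the convolution varieties of \cite{Zhu} and \cite{BS}. What matters here is that they lift to characteristic zero.

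\begin{prop}\label{tower}
\begin{enumerate}
\item The generic fibre of $Y_N$ is $\F^{N+1}$, and $\mathcal L_n$ is a model of $\mathrm{pr}_n^*L$.
\item At a point $(x,\dots,x)$, the norm defined by $\mathcal L_n$ is $p^{\delta([0,n-1],n)}\|\cdot\|_0$.
\item The $\mathbb Q$-line bundle $\bigotimes_{n=0}^N\mathcal L_n^{1/p^n}$ is nef on the special fibre.
\end{enumerate}
\end{prop}
\begin{proof}
Define $\beta_n\in G(W(R)[\frac1p])$ by $\beta_0=k_0$ and $\beta_{n+1}=F(\beta_n\mu(p))\,k_{n+1}$. By induction, the action of $H^{N+1}$ replaces $\beta_n$ by $\beta_nh_n$.

(1) When $p$ is invertible put $\gamma_n=w_0(\beta_n)\in G(R)$. The points $\gamma_no$ define a morphism to $\F^{N+1}$. It is an isomorphism by induction on $N$, since on each fibre of $Y_N\to Y_{N-1}$ the map $\gamma_No$ is a translation of $\F$. The vector $\gamma_n\tau$ identifies $\mathcal L_n$ with $\mathrm{pr}_n^*L$.

(2) Choose $k_n\in G(A)$ successively as in lemma \ref{modif}, so that $g_{[0,n]}=g_{[0,n-1]}\ph^{-n}(k_n\mu(\xi))$. There is a ring homomorphism $A\to W(\O_C)$ with ghost components $(\theta_i)_i$. The images of the $k_n$ define a point of $Y_N(\O_C)$. For $i\ge1$ we have $\theta_i(\mu(\xi))=(\sigma^i\mu)(p)=w_i(\mu(p))$. So at this point
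$$
\gamma_n=\theta_n(g_{[0,n-1]})\,\theta(k_n).
$$
Hence $\gamma_no=x$ and $\gamma_n\La_{\O_C}=\theta_n(\La_{[0,n-1]})$. The claim follows since $\gamma_n\tau$ generates the fibre of $\mathcal L_n$.

(3) For $R$ perfect of characteristic $p$, consider the lattices $\La^0=\La_{W(R)}$ and $\La^{n+1}=F^{-n}(\beta_n\mu(p))\La_{W(R)}$. Then $\La^n=F^{-n}(\beta_n)\La_{W(R)}$ contains $\La^{n+1}$. The $p$-adic graded pieces of $\La^n/\La^{n+1}$ are vector bundles. The product of their determinants has transition character $\chi(w_0(h_n))^{1/p^n}$, so it is $\mathcal L_n^{1/p^n}$.

Bhatt and Scholze extend the determinant multiplicatively to such $p$-power torsion modules, and prove that $\det(\La^0/\La')$ is ample on the perfect scheme of sublattices $\La'\subset\La^0$ of given colength (\cite{BS} th.~5.7 and th.~8.3). On the perfection of the special fibre, our line bundle is $\det(\La^0/\La^{N+1})$. It is thus the pullback of an ample line bundle.
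\end{proof}

\subsection{The maximum principle}

\begin{lemme}\label{ordinary}
There is a nonempty open subset $G^\ord\subset G_{\overline{\mathbb F}_p}$, independent of $C$, with the following property. If $\ph(g)=gk\mu(\xi)$ and the image of $k$ in $G(\kappa)$ lies in $G^\ord$, then the period of $g$ lies in $\F^\ord$.
\end{lemme}
\begin{proof}
Let $U$ be the unipotent radical of the Borel subgroup opposite to $B$. It is an affine space over $\Zp$. Let $q:UB\to U$ be the projection of the big cell. The $\mu$-weights of $U$ are $\ge0$, so conjugation by $\mu(t)$ extends to an endomorphism $\mu_t$ of $U$ for all $t\in\mathbb A^1$. We want to solve
\begin{equation}\label{fix}
y=q\big(k\,\mu_\xi(\ph(y))\big),\qquad y\in U(A).
\end{equation}
Over the residue field the equation reads $y=q(k\,\mu_0(y^{(p)}))$. Frobenius has zero differential, so this defines a subscheme of $(G\times U)_{\overline{\mathbb F}_p}$ which is \'etale over $G$. It contains $(1,1)$. Let $G^\ord$ be its image.

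If $k$ reduces into $G^\ord$, there is a solution over $\kappa$. Equation (\ref{fix}) modulo $p$ is again \'etale, so the solution lifts to $\O_{C^\flat}$. Lifting from $A/p^n$ to $A/p^{n+1}$ amounts to an \'etale system $u-Ju^{(p)}=c$ over $\O_{C^\flat}$. This is solvable over $\kappa$, since an \'etale endomorphism of a vector group is onto, and hence over $\O_{C^\flat}$. So (\ref{fix}) has a solution $y$.

Then $g'=gy$ satisfies $\ph(g')=g'\beta\mu(\xi)$ with $\beta\in B(A)$. By Lang's theorem the same equation has a solution $g''\in B(W(C^\flat))$, and $g'\in G(\Zp)g''$. The period of $g''$ is $o$, because $B\subset P$.
\end{proof}

The next statement is a local analogue of the $q$-expansion principle.

\begin{prop}\label{maximum}
For $s\in H^0(\F_C,L^m)$ and $x\in\F(C)$ we have $\|s(x)\|_\Hdg\le\max_{\F^\ord}\|s\|_\Hdg$.
\end{prop}
\begin{proof}
By scaling, it suffices to assume that the maximum is at most $1$ and to prove $\|s(x)\|_\Hdg\le1$. Define a regular function $f$ on $G_C$ by $s(\gamma o)=f(\gamma)(\gamma\tau)^m$. Choose $(g,k)$ with period $x$. Then $\|s(x)\|_\Hdg=|f(\theta(gk))|$. We put $(g,k)$ in a family.

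Let $R_0$ be the affinoid algebra of the generic fibre of the formal completion of $G_{\O_{C^\flat}}$. It is a normal domain and its sup norm is multiplicative. Let $R$ be its integral closure in an algebraic closure $K$ of its fraction field. Let $\Sigma$ be the set of absolute values on $K$ extending the sup norm, and give $R$ the norm $\max_{\eta\in\Sigma}|\cdot|_\eta$. Extend evaluation at $1\in G$ to a homomorphism $e:R\to C^\flat$. An element of $R^\circ$ has its minimal polynomial in $R_0^\circ[X]$, so $e(R^\circ)\subset\O_{C^\flat}$.

By smoothness the tautological point of $G(R^\circ)$ lifts to $u\in G(W(R^\circ))$. Put $\mathbf k=k\,e(u)^{-1}u$, so that $e(\mathbf k)=k$. The ring $R$ is perfect and its finite \'etale covers split. Lang's theorem therefore gives $\mathbf g\in G(W(R))$ with $\ph(\mathbf g)=\mathbf g\mathbf k\mu(\xi)$. After multiplying on the left by an element of $G(\Zp)$ we have $e(\mathbf g)=g$. Let $R^\sharp=W(R^\circ)/\xi$. By lemma \ref{integral} we get an element
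$$
\mathbf f=f(\mathbf g\mathbf k\bmod\xi)\in R^\sharp[\tfrac1p],\qquad e(\mathbf f)=f(\theta(gk)).
$$

For $\eta\in\Sigma$, the completion of $K$ at $\eta$ is the tilt of an algebraically closed extension $C_\eta$ of $C$, and $\mathbf g$ gives a Breuil--Kisin--Fargues module for $C_\eta$. There $\mathbf k$ reduces to the generic point of $G_\kappa$. By lemma \ref{ordinary} the period lies in $\F^\ord$, so the image of $\mathbf f$ lies in $\O_{C_\eta}$.

Finally $R^\sharp/p=R^\circ/\xi$ injects into $\prod_\eta\O_{C_\eta}/p$, by the definition of $R^\circ$. Removing the powers of $p$ from a denominator one at a time, we see that $\mathbf f$ comes from $R^\sharp$. Hence $e(\mathbf f)\in\O_C$.
\end{proof}

\subsection{The Hodge metric}

\begin{theo}\label{main}
\begin{enumerate}
\item The Hodge norms extend uniquely to a continuous metric on $L$ over $\F_C^{\mathrm{an}}$, and this metric is semipositive.
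\item For $x\in\F(C)$ we have $\|\cdot\|_\Hdg=p^{c_\mu}e^{-\psi(x)}\|\cdot\|_0$ on $L_x$, where $c_\mu$ is given by (\ref{cmu}) and
$$
\psi(x)=\sup_{m\ge1}\ \sup_{0\ne s\in H^0(\F_C,L^m)}\ \frac1m\log\frac{\|s(x)\|_0}{\max_{\F^\ord}\|s\|_0}.
$$
\item Its Monge--Amp\`ere measure is the $G(\Zp)$-invariant measure on $\F^\ord$ of mass $\deg_L\F$. Any continuous semipositive metric with this measure is a constant multiple of the Hodge metric.
\end{enumerate}
\end{theo}
\begin{proof}
(1) Restrict the $\mathbb Q$-line bundle of proposition \ref{tower}(3) to the closure in $Y_N$ of the diagonal of $\F^{N+1}$, and take its root of order $\sum_{n\le N}p^{-n}$. This is a nef $\mathbb Q$-model of $L$. By propositions \ref{tower}(2) and \ref{limit}, the resulting metrics converge uniformly on $\F(C)$ to the Hodge norms. Since $\F(C)$ is dense, they converge uniformly on $\F_C^{\mathrm{an}}$.

(2) By proposition \ref{maximum}, the sup norm of $s$ for the Hodge metric is $p^{mc_\mu}\max_{\F^\ord}\|s\|_0$. This gives $\psi(x)\le(c_\mu-\delta_\Hdg(x))\log p$. Point (1) and (P1) give equality.

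(3) Let $f\ge0$ be continuous and zero on the compact set $\F^\ord$. All sup norms are attained on $\F^\ord$, so they do not change when the metric is multiplied by $e^{-tf}$ with $t\ge0$. By (P2) the measure is supported on $\F^\ord$. It is invariant under $G(\Zp)$, which acts transitively on this set. Uniqueness is (P3).
\end{proof}

\begin{exem}
For $G=\GL_2$ the function $\psi$ is the classical Green function of $\mathbb P^1(\Qp)$. If $u\in L_x$ is nonzero and $\bar t\in L_x$ is the image of $t\in\Zp^2$, one finds
$$
\log\|u\|_\Hdg=-\int_{\Zp^2}\log|\bar t/u|\,dt .
$$
\end{exem}

\section{Minimality of integral models}\label{s6}

In this section formal schemes are separated, flat and locally formally of finite type over the ring of integers of a finite extension of $\breve{\mathbb Q}_p$. Generic fibres are adic spaces. A line bundle $\om$ on $\M$ defines an $\O^+$-module $\om^+$ on $\M_\eta$. As in \cite{F2}, an $\O^+$-module on $\X_\eta$ is {\it locally free on $|\X|$} if it is free over the generic fibres of an open covering of $\X$.

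Positivity of the Hodge bundle is used to extend morphisms in \cite{F2} and in \cite{BST} \S4. The following version needs neither smoothness nor Bartenwerfer's vanishing theorem.

\begin{prop}\label{extension}
Suppose that $\om$ has nonzero degree on every complete curve in $\M_\red$, and let $\X$ be normal. A morphism $f:\X_\eta\to\M_\eta$ extends to $\X\to\M$ if and only if $f^*\om^+$ is locally free on $|\X|$.
\end{prop}
\begin{proof}
The condition is clearly necessary. Extensions are unique, so for the converse we may assume that $\X=\mathrm{Spf}\,R$ with $R$ a domain and that $f^*\om^+$ is free. Recall that the functions on a normal affine formal scheme are the sections of $\O^+$ on its generic fibre (\cite{dJ} th.~7.4.1).

{\it Tubes.} The tube of a closed point of $\X$ is connected, by the fact just recalled. It is a closed subspace of an open ball. So any two of its classical points lie in a connected affinoid $U$ which is relatively compact in a larger affinoid $U'$ of the tube. By Raynaud's theory there is a normal formal model $\U'$ of $U'$ in which $U$ comes from an open $\U$, and on which $f$ extends to $\U'\to\M$. By normality the pullback of $\om$ to $\U'$ is trivial. The closure of $\U_\red$ in $\U'_\red$ is connected, and it is proper because $U$ is relatively compact in $U'$ (\cite{Lu} \S2). By the hypothesis on $\om$ it maps to a point. Thus $\spe\circ f$ is constant on the classical points of the tube.

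{\it The underlying map.} Every point of $|\X|$, and every specialization $z\rightsquigarrow z'$, lifts to $|\X_\eta|$. To see this, take a discrete valuation ring of $\mathrm{Frac}\,R$ dominating $R_z$, and compose it with a valuation of its residue field centred at $z'$.

Each quasi-compact open of $\X_\eta$ has a formal model $\U$ with morphisms $\alpha:\U\to\X$ and $\beta:\U\to\M$. By the first step, the two maps $\U_\red\times_{\X_\red}\U_\red\to\M_\red$ agree on closed points, hence on all points. So $\spe\circ f=\bar f\circ\spe$ for a map $\bar f:|\X|\to|\M|$.

Let $Z\subset|\M|$ be closed. Then $\bar f^{-1}(Z)$ is the union of the constructible sets $\alpha(\beta^{-1}Z)$, and its complement is likewise a union of constructible sets. By compactness of the constructible topology, $\bar f^{-1}(Z)$ is constructible. It is stable under specialization because specializations lift. So it is closed, and $\bar f$ is continuous.

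{\it Functions.} If $\bar f$ maps an affine open $\mathrm{Spf}\,R'$ into an affine open $\mathrm{Spf}\,R''$, then $f^*$ maps $R''$ to $\O^+((\mathrm{Spf}\,R')_\eta)=R'$. It sends an ideal of definition into every open maximal ideal, so it is continuous. These maps glue to the required extension.
\end{proof}

Let $(G,b,\mu)$ be an unramified local Shimura datum, with the sign of $\mu$ chosen as in section \ref{s4}. Fargues's conjecture assumes a natural integral model $\M$ of the local Shimura variety of level $G(\Zp)$ (see \cite{SW2} \S25.1 and \cite{BP}). We use only that $\M$ is normal and carries its Hodge line bundle $\om$, in the following sense.
\begin{enumerate}
\item[(M1)] The perfection of $\M_\red$ is the affine Deligne--Lusztig variety $X_\mu(b)$. On it, $\om=\det(M/b\sigma M)$, where $M$ is the universal lattice.
\item[(M2)] At a point of $\M(\O_C)$ with Breuil--Kisin--Fargues module $M$, the fibre of $\om$ is the product of the determinants of the $\xi$-adic graded pieces of $M/A\ph(M)$.
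\end{enumerate}
For unramified Rapoport--Zink spaces (\cite{RZ}) both properties are part of Dieudonn\'e theory. The graded pieces in (M2) are the images of $\theta(M)$ in the $\La_C/\Fil_i(x)$. This identifies $\om$ with $\pi_{HT}^*L$ at infinite level, and the identification differs from the usual Hodge--Tate comparison by a constant. The metric $p^{c_\mu}e^{-\psi}\|\cdot\|_0$ is $G(\Zp)$-invariant, so it descends to a metric on $\om$ over $\M_\eta$. We call it the {\it equilibrium metric}. Its definition involves only the generic fibre.

\begin{theo}\label{minimal}
\begin{enumerate}
\item The sheaf $\om^+$ is the unit ball of the equilibrium metric.
\item Let $\X$ be normal. A morphism $f:\X_\eta\to\M_\eta$ extends to $\X\to\M$ if and only if, locally on $|\X|$, $f^*\om$ has a section of constant norm $1$ for the equilibrium metric.
\end{enumerate}
In particular $\M$ is determined by $\M_\eta$ and its Hodge--Tate period map.
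\end{theo}
\begin{proof}
By (M2) the fibres of $\om$ are the unit balls of the Hodge norms. So (1) is theorem \ref{main}(2).

On a complete curve in $X_\mu(b)$, choose a constant lattice $\La^0$ containing $M$. The line bundle $\mathcal L=\det(\La^0/M)$ has positive degree (\cite{BS} th.~8.3). Since $b\sigma\La^0$ is again constant, $\det(\La^0/b\sigma M)\simeq\mathcal L^p$. By (M1), $\om\simeq\mathcal L^{p-1}$. Now (2) follows from (1) and proposition \ref{extension}.
\end{proof}

\begin{rema}
Proposition \ref{extension} also applies to the flat closures of Rapoport--Zink spaces of parahoric level. Such a space is closed in a product of spaces without additional structure, and one takes for $\om$ the product of their Hodge line bundles. It applies as well to the $p$-adic completion of any integral model of a Shimura variety which is finite over a Siegel moduli scheme, where the Hodge line bundle is ample (\cite{FC} ch.~V). In both cases $\om^+$ is given by theorem \ref{main} for general linear groups, or by theorem \ref{green}.
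\end{rema}

Our proof of theorem \ref{main} uses that $G$ is reductive over $\Zp$, and we leave the following open.

\begin{question}
For an arbitrary parahoric group scheme, is the Hodge metric still semipositive, with Monge--Amp\`ere measure carried by finitely many compact orbits?
\end{question}

\end{document}
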